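\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\sort}{\mathrm{sort}}
\newcommand{\scan}{\mathrm{scan}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Adv}{\textsc{Advance}}

\begin{document}

\title{On Static and Dynamic Breadth-First Search\\
with Near-Sorting I/O Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the breadth-first search (BFS) levels of an undirected graph with
$N$ vertices and edges can be computed with $O(\sort(N)\log^2 B)$ expected I/Os,
and maintained under arbitrary edge insertions and deletions with
$O(\sort(N)\log B)$ expected I/Os per update. For sparse graphs on $n$ vertices,
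the best previous bounds were $O(n/B^{1/2}+\sort(n))$ for the static problem and
amortized $O(n/B^{2/3}+\sort(n)\log B)$ for $\Theta(n)$ updates of the same kind.
For sequences of $\Omega(n)$ deletions we give a deterministic algorithm with
$O(N/B)$ amortized I/Os per update, which is optimal on sparse graphs.
\end{abstract}

\section{Introduction}

Given an undirected graph with $n$ vertices and a source $s$, breadth-first
search (BFS) groups the vertices into levels by their distance from $s$. This
takes linear time in internal memory. On disk, however, the best algorithms known
for general sparse graphs are slower than scanning by a factor that is polynomial
in the block size. The reason is that an adjacency list is requested only one
step before it is needed.

In dynamic BFS, edges are inserted or deleted online, and all levels must be
written out after every update, with the unreachable vertices listed last. An
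update sequence is \emph{incremental} if it has only insertions,
\emph{decremental} if it has only deletions, and \emph{mixed} otherwise.

\subsection{Computation model.}
We work in the model of Aggarwal and Vitter~\cite{AV}. A word has
$\Theta(\log n)$ bits, internal memory holds $M$ words, and one I/O moves a block
of $B\ge2$ words. Graphs are simple, and $N$ is $n$ plus the largest number of
edges present at any time. We write $\scan(N)=N/B$,
$\sort(N)=(N/B)\max\{1,\log_{M/B}(N/B)\}$ and $L=\lceil\log_2B\rceil$. We assume
that $M/B$ exceeds a suitable constant and that $n\ge BL^2$. The latter only
excludes graphs whose vertices fill fewer than $L^2$ blocks.

Many of our steps handle less than a block of data and must not pay a whole I/O.
We therefore keep working lists on a stack whose top $\Theta(B)$ words are
buffered, so a push or pop costs $O(1/B)$ amortized I/Os per word. Consider a step
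that pops $x=O(N)$ words, scans and sorts them a constant number of times, and
pushes $O(x)$ words. If $x\le B$, it runs in internal memory. Hence its amortized
cost is always $O((x/N)\,\sort(N))$, with no rounding term. We call $x$ the
\emph{volume} of the step.

\subsection{Results.}
Meyer~\cite{Meyer} proved that, on sparse graphs, $\Theta(n)$ insertions or
$\Theta(n)$ deletions can be handled with amortized
$O(n/B^{2/3}+\sort(n)\log B)$ I/Os each, with high probability. He asked for
better bounds, for shorter sequences, and for mixed sequences. We prove the
following for undirected graphs of any density.

\begin{itemize}
\item \emph{Static BFS} takes $O(\sort(N)\log^2B)$ expected I/Os
(Theorem~\ref{thm:static}). To our knowledge, the best bound for general sparse
graphs was still the $O(n/B^{1/2}+\sort(n))$ of Mehlhorn and Meyer~\cite{MM}.

\item After preprocessing of the same cost, \emph{every update of a mixed
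sequence} takes $O(\sort(N)\log B)$ expected I/Os (Theorem~\ref{thm:dynamic}).
For sequences of length at least $\log B\log N$, the same amortized bound can be
achieved with high probability. This removes the term $n/B^{2/3}$ from Meyer's
theorem, together with its monotonicity and sparsity hypotheses.

\item A \emph{decremental} sequence of length $r$ takes $O((r+n)\,\scan(N))$ I/Os
in total, deterministically (Theorem~\ref{thm:dec}). For sparse graphs and
$r=\Omega(n)$ this is $O(n/B)$ per update, the cost of writing the output.
\end{itemize}

All our algorithms always return the correct levels. The third bound is optimal
in the stated range. The first two miss the natural target $O(\sort(N))$ by
factors $\log^2B$ and $\log B$, and we do not know whether these are necessary.

\subsection{Organization of the paper.}
Section~\ref{sec:review} recalls the techniques we build on.
Section~\ref{sec:pre} defines an index for the graph, and
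Section~\ref{sec:alg} describes a search that uses it. In
Section~\ref{sec:analysis} we bound the cost of a search, use searches to build
the index, and derive the static and the fully dynamic result. Deletions are
treated in Section~\ref{sec:dec}, which is independent of
Sections~\ref{sec:pre}--\ref{sec:analysis}. Section~\ref{sec:concl} lists what
remains open.

\section{Review of Earlier BFS Algorithms}\label{sec:review}

\noindent{\bf Static BFS in external memory.}
Munagala and Ranade~\cite{MR} obtain level $t+1$ by sorting the neighbors of
level $t$ and discarding levels $t$ and $t-1$. They pay one random access per
vertex. Mehlhorn and Meyer~\cite{MM} cut an Euler tour of a spanning tree into
chunks of length $\mu$. When the search first meets a chunk, they load it into a
pool, which they scan once per level. On sparse graphs this costs
$O(n/\mu+n\mu/B+\sort(n))$ I/Os. Brodal et al.~\cite{BFMZ} use nested chunks and a
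hierarchy of pools to obtain a cache-oblivious version.

\medskip\noindent{\bf Dynamic BFS.}
Meyer~\cite{Meyer} feeds the pool according to the old levels and loads chunks
when a level has changed too much. As in the internal-memory algorithm of Even
and Shiloach~\cite{ES}, the cost is charged to the total change of all levels.
Beckmann, Meyer and Veith~\cite{BMV} implemented this approach with a
deterministic clustering.

\medskip\noindent{\bf Low-energy distributed BFS.}
Our main idea comes from networks in which a node should sleep until the search is
close. Chang et al.~\cite{CDHP} used the randomly shifted clustering of Miller,
Peng and Xu~\cite{MPX} to warn nodes in advance. Dani and Hayes~\cite{DH} reached
energy $\mathrm{polylog}(n)$ by clustering the original graph at all distance
scales. Ghaffari and Trygub~\cite{GT} gave a deterministic scheme based on
neighborhood covers. We take from these papers the multi-scale warnings, and the
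idea of building each scale with the help of the smaller ones. The fact that a
vertex is unusually far from its cluster center at only few scales goes back to
Haeupler and Wajc~\cite{HW} and Czumaj and Davies~\cite{CD}.

Here the warnings decide which adjacency lists move to a pool that is scanned
twice as often. We add three ingredients. Cluster labels are stored per chunk
instead of per vertex, so they take linear space in total. A single clustering per
scale suffices, because chunks near a cluster boundary simply skip that scale.
Finally, a sparse set of anchor vertices replaces $\log n$ by $\log B$ and also
absorbs the updates.

\section{Preprocessing}\label{sec:pre}

Until Lemma~\ref{lem:snapshot}, $G$ is a connected graph with distance function
$d$. Put
\[
\lambda=\lceil 64\ln(16B^3)\rceil,\qquad \Lambda=\lambda+5,\qquad
q=\lceil\log_2\min\{B^2,2n\}\rceil .
\]
Then $\lambda,\Lambda,q=O(L)$, and $2^q=\Omega(L^2)$. This section only defines
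the index. Its construction is given in Lemma~\ref{lem:build}.

\subsection{Chunks.}
As in~\cite{MM}, we use an Euler tour of a spanning tree. A spanning forest can be
found with $O(L\cdot\sort(N))$ I/Os~\cite{ABT}, and the tour can be ranked with
$O(\sort(N))$ I/Os~\cite{Chiang}. We regard the tour as fixed and rename each
vertex by its first position on it. Names then lie in $\{0,\dots,2n-1\}$, and
$d(u,v)\le|u-v|$.

For a \emph{scale} $0\le i\le q$, an \emph{$i$-chunk} is a nonempty class of
vertices with the same value of $\lfloor v/2^i\rfloor$. Its smallest vertex is its
\emph{leader}. Chunks are nested, and two vertices of an $i$-chunk are at distance
less than $2^i$. There are at most $1+2n/2^i$ chunks of scale $i$, hence $O(n)$
chunks in total.

\subsection{Randomly shifted centers.}
For every scale $i$ and vertex $u$, draw independently an integer
$X_i^*(u)\ge0$ with $\Prob[X_i^*(u)\ge j]=(63/64)^j$, and let
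$X_i(u)=\min\{\lambda,X_i^*(u)\}$. The \emph{score} of $u$ at $v$ is
$X_i(u)-d(u,v)/2^i$. The \emph{center} $c_i(v)$ is the vertex with the highest
score at $v$; ties go to the smallest name. Let $\ell_i(v)=d(v,c_i(v))$. This is a
capped, discrete form of the clustering in~\cite{MPX}. Since the score of $v$ at
itself is nonnegative, $\ell_i(v)\le\lambda2^i$.

Let $T$ be an $i$-chunk with leader $x$. We call $T$ \emph{padded} if all vertices
within distance $3\cdot2^i$ of $x$ have the same center at scale $i$. The
\emph{label} of $T$ consists of $c(T)=c_i(x)$, $\ell(T)=\ell_i(x)$, and a bit
telling whether $T$ is padded.

\begin{lemma}\label{lem:centers}
Let $v$ be a vertex.
\begin{enumerate}
\item[(a)] $\sum_{i<q}\E[\ell_i(v)]/2^i\le2\lambda$.
\item[(b)] If at most $B^3$ vertices are at distance less than $(\lambda+9)2^i$
from $v$, then the $i$-chunk of $v$ is padded with probability at least $3/4$.
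\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Phi_i=\E[\max_u(X_i(u)-d(u,v)/2^i)]$, so that $0\le\Phi_i\le\lambda$.
Substituting $u=c_i(v)$ on the left gives
\[
\max_u\Big(X_i(u)-\frac{d(u,v)}{2^{i+1}}\Big)\ \ge\
\max_u\Big(X_i(u)-\frac{d(u,v)}{2^{i}}\Big)+\frac{\ell_i(v)}{2^{i+1}} .
\]
As $X_i$ and $X_{i+1}$ have the same distribution, it follows that
$\E[\ell_i(v)]/2^{i+1}\le\Phi_{i+1}-\Phi_i$. The sum telescopes.

(b) Let $U$ be the set of vertices in question. First let only the vertices of $U$
compete at $v$, with the uncapped values $X_i^*$. Fix $u\in U$ and condition on the
values of all others. Let $j\ge0$ be the least value of $X_i^*(u)$ with which $u$
wins. If $X_i^*(u)\ge j+9$, then $u$ leads by at least $9$, and this has $(63/64)^9$
times the probability that $u$ wins. Summing over $u$, the winner leads by at least
$9$ with probability at least $(63/64)^9\ge1-9/64$.

The cap changes some value in $U$ with probability at most
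$B^3(63/64)^\lambda\le1/16$. Vertices outside $U$ have score at most $-9$, while
the winner has a nonnegative score. So with probability more than $3/4$, the center
$c_i(v)$ leads every other vertex by at least $9$. Moving from $v$ to a vertex
within distance $4\cdot2^i$ changes each score by at most $4$. All these vertices
therefore have the same center, and the chunk of $v$ is padded.
\end{proof}

\subsection{Anchors and groups.}
Let $S_0$ contain the leaders of all $q$-chunks and, in addition, each vertex
independently with probability $B^{-2}$. Then $\E|S_0|=O(1+n/B^2)$. The set $S$ of
\emph{anchors} is the union of $S_0$ and a set of $O(L)$ further vertices, which is
chosen independently of all our random choices. Let $\rho(v)=d(v,S)$, and note
that $\rho(v)<2^q$.

The search will run in a graph $G'$ on the same vertices, with distance function
$d'$ and $O(N)$ edges. It too is independent of the random choices, and it
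\emph{differs from $G$ only in edges that join two anchors}. On first reading one
may take $S=S_0$ and $G'=G$. Chunks, labels and $\rho$ always refer to $G$. We use
the following fact:
\begin{equation}\label{eq:same}
\text{A walk from $v$ of length at most $\rho(v)$ in one of $G,G'$ is also a walk
in the other.}
\end{equation}
Indeed, by induction along the walk, each of its edges leaves a vertex at distance
less than $\rho(v)$ from $v$ in $G$, and such a vertex is not an anchor.

An $i$-chunk is \emph{light} if $i=0$, or if $\rho(v)\ge\Lambda2^i$ for all its
vertices $v$. Subchunks of light chunks are light. Fix a \emph{height}
$0\le k\le q$. The \emph{class} $h(v)$ is the largest $i\le k$ for which the
$i$-chunk of $v$ is light, and that chunk is the \emph{root chunk} of $v$. The root
chunks partition the vertices. We combine them into \emph{groups}:
\begin{itemize}
\item All root chunks of class $k$ form the \emph{top group}. It is empty if $k=q$,
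since every $q$-chunk contains an anchor.
\item For $h<k$, a root chunk of class $h$ joins the group $(a,h)$, where $a$ is the
smallest anchor nearest to its leader.
\end{itemize}

\begin{lemma}\label{lem:diam}
Two vertices in a group of class $h<k$ are at distance at most
$w_h:=(4\Lambda+6)2^h$ in $G'$.
\end{lemma}

\begin{proof}
Let $v$ lie in a root chunk of the group $(a,h)$ with leader $x$. The $(h+1)$-chunk
of $x$ is not light, so $d(x,a)=\rho(x)<(\Lambda+1)2^{h+1}$. By~\eqref{eq:same},
this bound also holds for $d'(x,a)$. If $h=0$, then $v=x$. Otherwise
$d(v,x)<2^h\le\rho(v)$, so $d'(v,x)<2^h$. Thus $d'(v,a)\le(2\Lambda+3)2^h$.
\end{proof}

The \emph{record} of $v$ holds its adjacency list in $G'$ and the labels of the
chunks of scale less than $k$ that $v$ leads. The \emph{index of height $k$} stores
the records of each group contiguously. Every adjacency entry also gives the
address, length and class of the neighbor's group. Let $\omega(v)$ be
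$1+\deg_{G'}(v)$ plus the number of chunks led by $v$. The record of $v$ has
$O(\omega(v))$ words, and $\sum_v\omega(v)=O(N)$.

Suppose we know the labels of all scales below $k$. Suppose we also know $\rho(v)$
and the smallest nearest anchor for all $v$ with $\rho(v)\le(\Lambda+1)2^k$. Then
the index can be \emph{assembled} with $O(L)$ scans and sorts: we find the light
chunks scale by scale, sort the records by group, and attach the group data to the
adjacency entries.

\section{The Search Algorithm}\label{sec:alg}

A \emph{search} receives an index of height $k$, a depth $D$, and a set of sources.
Each source $x$ has a start time $a(x)\in[0,D]$ that is a multiple of $2^k$. Let
\[
f(v)=\min_x\big(a(x)+d'(x,v)\big),\qquad V_t=\{v: f(v)=t\}.
\]
For every $v$ with $f(v)\le D$, the search reports $f(v)$ and the smallest source
attaining the minimum. We need two kinds of searches. A \emph{short} search has
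$D=O(L2^k)$. A \emph{complete} search has $k=q$, $D=n$, and all start times $0$.

\medskip\noindent{\bf The state.}
At time $t$ we hold $V_{t-1}$, $V_t$ and a list of \emph{open} groups. A group $g$
of class $h<k$ is opened at the time $t_g=\min_{v\in g}f(v)$, as soon as $V_{t_g}$
is known. It is closed after time $t_g+w_h$. By Lemma~\ref{lem:diam}, all its
vertices have been reached by then, so it is never met again. The top group is
always open and has $t_g=0$.

\medskip\noindent{\bf Advancing by $2^i$ levels.}
For a multiple $t$ of $2^i$, the call $\Adv(i,t,\YY)$ takes the state from time $t$
to time $t+2^i$. Here $\YY$ is the pool of the parent call, and $\YY=\emptyset$ if
$i=k$. The call selects its own \emph{pool} $\HH$ of records as follows.

\begin{enumerate}
\item \emph{Read.} Read from the index all open groups of class $i$. If $i<k$, also
read the open groups of class greater than $i$ that were opened strictly after the
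start time of the parent call. Let $\ZZ$ be the set of records read.

\item \emph{Warn.} If $i<k$, every $i$-chunk $T'\subseteq\YY\cup\ZZ$ that meets
$V_t$ issues the \emph{warning} $(c(T'),\ell(T'))$.

\item \emph{Filter.} An $i$-chunk $T\subseteq\YY$ is \emph{kept} if it is not padded,
or if there is a warning $(c(T),\ell)$ with $\ell\le\ell(T)+3\cdot2^i$. Let $\HH$ be
the union of $\ZZ$ and the kept chunks.

\item \emph{Recurse.} If $i>0$, call $\Adv(i-1,t,\HH)$ and then
$\Adv(i-1,t+2^{i-1},\HH)$. If $i=0$, output $V_t$ and collect its neighbors from
$\HH$. Each neighbor inherits the smallest source among its neighbors in $V_t$.
Remove $V_{t-1}\cup V_t$ to obtain $V_{t+1}$, and update the list of open groups.
\end{enumerate}

A pool of scale $i$ is a union of $i$-chunks, and all its vertices have class at
least $i$. Thus the labels used in Steps~2 and~3 are present. For Step~3 we sort
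the warnings and chunks by center and use the smallest $\ell$ for each center. Apart
from the reads and the recursion, a call consists of a constant number of scans and
sorts.

\medskip\noindent{\bf The main loop.}
For $t=0,2^k,2\cdot2^k,\ldots$ up to $D$, we do the following. If some source has
start time $t$, we add to $V_t$ all such sources that are not in an earlier level,
keep the smallest source for each vertex, and open their groups. Then we call
$\Adv(k,t,\emptyset)$.

\begin{lemma}\label{lem:correct}
In a call $\Adv(i,t,\YY)$, the pool $\HH$ contains every vertex $v$ such that
\begin{equation}\label{eq:need}
h(v)\ge i\quad\text{and}\quad t_g\le t\le f(v)<t+2^i,
\quad\text{where $g$ is the group of $v$.}
\end{equation}
Consequently the search is correct.
\end{lemma}

\begin{proof}
For $i=0$, every vertex of $V_t$ satisfies~\eqref{eq:need}. The neighbors of $V_t$
lie in $V_{t-1}\cup V_t\cup V_{t+1}$. Moreover, the sources attaining $f(v)$ are
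those of the neighbors of $v$ in the preceding level, and possibly $v$ itself. So
the first claim implies that Step~4 and the main loop form each level correctly. We
prove that claim by induction over the calls, in the order in which they begin. We
may assume that the state at time $t$ is correct.

First we show that every $v$ satisfying~\eqref{eq:need} lies in $\YY\cup\ZZ$. Its
group $g$ is open at time $t$, because $t_g\le t\le f(v)$. If $g$ is not read, then
$h(v)>i$ and $t_g\le t'$, where $t'$ is the start time of the parent call. Then $v$
satisfies~\eqref{eq:need} for the parent call, and $v\in\YY$.

It remains to show that if $v\in\YY$ satisfies~\eqref{eq:need} and its $i$-chunk $T$
is padded, then $T$ is kept. As $h(v)\ge i+1$, we have $\rho(v)\ge2\Lambda2^i$. No
source starts strictly between $t$ and $t+2^i$. Hence a shortest path to $v$ from a
source attaining $f(v)$ contains a vertex $u\in V_t$ with $d'(u,v)<2^i$.
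By~\eqref{eq:same}, $d(u,v)<2^i$.

Let $T'$ be the $i$-chunk of $u$. All its vertices are within distance $2\cdot2^i$ of
$v$, so their $\rho$-values are at least $\Lambda2^i$. Thus $h(u)\ge i$. Since
$f(u)=t$, the vertex $u$ satisfies~\eqref{eq:need}. By the first part,
$T'\subseteq\YY\cup\ZZ$, and $T'$ issues a warning. The leaders of $T$ and $T'$ are
within distance $3\cdot2^i$, and $T$ is padded. Therefore $c(T')=c(T)$ and
$\ell(T')\le\ell(T)+3\cdot2^i$, so $T$ is kept.
\end{proof}

\section{Analysis}\label{sec:analysis}

We first bound how often a record is handled. Let $p_i(v)$ be the number of calls of
scale $i$ whose pool contains $v$.

\begin{lemma}\label{lem:pool}
In a short or complete search, every nonempty group is read $O(L)$ times, and
$\E[\sum_ip_i(v)]=O(L)$ for every vertex $v$. This holds even if the sources and
start times depend on the random choices.
\end{lemma}

\begin{proof}
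A group of class $h<k$ is read by at most $w_h/2^h+1=O(L)$ calls of scale $h$. A
nonempty top group occurs only in a short search, and is read by at most
$D/2^k+1=O(L)$ calls of scale $k$. Let $P=O(L)$ be a common bound. At a scale $i$
below its class, a group is read at most once. This is because a read requires
$t'<t_g\le t'+2^i$ for the start time $t'$ of the parent, which is a multiple of
$2^{i+1}$, and only the second child can perform it. This proves the first claim.

Fix $v$ and let $h=h(v)$. We have $p_i(v)=0$ for $i>h$, and $p_h(v)\le P$. Each call
has two children, so
\begin{equation}\label{eq:double}
p_i(v)\le1+2p_{i+1}(v)\qquad(i<h).
\end{equation}
Now let $i<h$, and suppose that the $i$-chunk $T$ of $v$ is padded. If $T$ is kept at
time $t$, then the warning came from a chunk $T'$ that has the same center and
contains some $u\in V_t$. Walking through the two leaders and their center gives
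\[
d(u,v)\le 2^i+\ell(T')+\ell(T)+2^i\le 2\ell(T)+5\cdot2^i
\le(2\lambda+5)2^i\le\rho(v).
\]
By~\eqref{eq:same}, $|f(v)-t|\le d'(u,v)\le2\ell(T)+5\cdot2^i$. At most
$4\ell(T)/2^i+11$ multiples $t$ of $2^i$ satisfy this. Since $T$ is padded,
$c_i(v)=c(T)$, and so $\ell(T)\le\ell_i(v)+2^i$. Adding the one possible read, we get
\begin{equation}\label{eq:padded}
p_i(v)\le Q_i:=16+4\ell_i(v)/2^i .
\end{equation}

Let $\chi_i$ be $0$ if the $i$-chunk of $v$ is padded, and $1$ otherwise. Define
$\bar p_h=P$ and $\bar p_i=Q_i+2\chi_i\bar p_{i+1}$ for $i<h$.
By~\eqref{eq:double} and~\eqref{eq:padded}, $p_i(v)\le\bar p_i$, whatever the sources
are.

Condition on $S_0$ and $S$, which fixes $h$. Call $v$ \emph{crowded} if more than
$B^3$ vertices are at distance less than $d(v,S_0)$ from it. Suppose that $v$ is not
crowded. For $i<h$ we have $d(v,S_0)\ge\rho(v)\ge2\Lambda2^i\ge(\lambda+9)2^i$, so
Lemma~\ref{lem:centers}(b) gives $\E[\chi_i]\le1/4$. The variable $\chi_i$ depends
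only on $X_i$, whereas $\bar p_{i+1}$ depends only on the larger scales. Hence
$\E[\bar p_i]\le\E[Q_i]+\E[\bar p_{i+1}]/2$. Summing over $i$ and using
Lemma~\ref{lem:centers}(a),
\[
\sum_{i\le h}\E[\bar p_i]\le2\Big(P+\sum_{i<h}\E[Q_i]\Big)
\le2(P+16q+8\lambda)=O(L).
\]
If $v$ is crowded, then none of the $B^3$ vertices closest to $v$ was sampled. This
has probability at most $(1-B^{-2})^{B^3}\le e^{-B}$. In that
case~\eqref{eq:double} alone gives $\sum_ip_i(v)=O(L2^q)=O(LB^2)$, which adds $O(L)$
to the expectation.
\end{proof}

\begin{lemma}\label{lem:search}
A short or complete search takes $O(L\cdot\sort(N))$ expected I/Os.
\end{lemma}

\begin{proof}
There are at most $k|S|+1$ groups, and $\E|S|=O(L+n/B^2)$. By
Lemma~\ref{lem:pool}, the expected number of reads is
$O(L^3+L^2n/B^2)=O(Ln/B)$, where we use $n\ge BL^2$. Each read costs $O(1)$ I/Os
beyond scanning the data, which become part of a pool. The main loop adds sources
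$O(L)$ times, with $O(1)$ sorts each time.

The pools of the active calls lie on the stack, with the state on top. A call
touches only the state, its own pool and the pool of its parent. It therefore
suffices to show that the expected total volume is $O(LN)$.

\emph{Pools.} Each pool is handled by its own call and by two children. The volume is
$O(\sum_v\omega(v)\sum_ip_i(v))$, which has expectation $O(LN)$ by
Lemma~\ref{lem:pool}.

\emph{Levels and call frames.} At most $k+1$ calls start or end at any time $t$, so
the sets $V_t$ contribute $O(Ln)$. The number of calls is $O(D+2^k)=O(Ln)$.

\emph{Open groups.} A group of class $h<k$ is on the list at the start or end of
$O(w_h+k)$ calls. If it is nonempty and $h\ge1$, then $\Lambda2^h<2^q$, because its
chunks are light and $\rho<2^q$. So the groups of one anchor contribute
$O(2^q+L^2)=O(2^q)$ in total. Finally,
$\E|S|\cdot2^q=O((L+n/B^2)\min\{B^2,n\})=O(Ln)$.
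\end{proof}

Searches are all we need to build the index.

\begin{lemma}\label{lem:build}
For $G'=G$ and $S=S_0$, the index of height $q$ can be built in $O(L)$ stages, each
taking $O(L\cdot\sort(N))$ expected I/Os.
\end{lemma}

\begin{proof}
The first stage renames the vertices, draws $S_0$, and writes the index of height $0$,
which has a single group and no labels. Given the index of height $k<q$, the next
stage draws $X_k$ and runs three short searches.
\begin{enumerate}
\item Every vertex $u$ is a source with $a(u)=(\lambda-X_k(u))2^k$, and
$D=\lambda2^k$. The source reported for $v$ is $c_k(v)$, and
$\ell_k(v)=f(v)-a(c_k(v))$.
\item The sources are the endpoints of all edges whose ends have different centers.
They start at time $0$, and $D=3\cdot2^k$. A $k$-chunk is padded if and only if no
source is at distance less than $3\cdot2^k$ from its leader.
\item The sources are the anchors, they start at time $0$, and
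$D=(\Lambda+1)2^{k+1}$.
\end{enumerate}
We can now assemble the index of height $k+1$. The cost follows from
Lemma~\ref{lem:search}. Since searches are exact, the labels of scale $k$ depend only
on $G$ and $X_k$, as Lemma~\ref{lem:pool} requires.
\end{proof}

Next we show that the preprocessing survives a few updates, and we drop the
connectivity assumption.

\begin{lemma}\label{lem:snapshot}
Any undirected graph $F$ can be preprocessed in $O(L)$ stages, each of
$O(L\cdot\sort(N))$ expected I/Os, so that the following holds. Let $F'$ differ from
$F$ in $O(L)$ edges, and let $F'$ and $s$ be independent of the random choices. Then
the BFS levels of $F'$ from $s$ can be computed with $O(L\cdot\sort(N))$ expected I/Os.
\end{lemma}

\begin{proof}
Let $G$ be $F$ together with a new vertex $z$ joined to the smallest vertex of each
component. Apply Lemma~\ref{lem:build} to $G$.

Given $F'$ and $s$, let $K$ be the union of the components of $F$ that contain $s$ or
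an endpoint of a changed edge. Obtain $G'$ from $G$ by applying the changes and
deleting the $O(L)$ edges between $z$ and $K$. No edge of $G'$ or $F'$ leaves $K$, and
the two graphs agree on $K$. So they have the same levels from $s$.

Let $S$ be $S_0$ plus the endpoints of all edges in which $G$ and $G'$ differ. One
complete search in $G$ from $S$, using the stored index, gives $\rho$ and the nearest
anchors. With these and the stored labels, we assemble an index of height $q$ for $G'$
and $S$. A complete search from $s$ with this new index gives the levels.
\end{proof}

Taking $F'=F$ gives the static result.

\begin{theorem}\label{thm:static}
The BFS levels of an undirected graph can be computed with $O(\sort(N)\log^2B)$
expected I/Os.
\end{theorem}

In the dynamic setting we output each level sorted by the original vertex names. The
output then reveals nothing about our random choices, so the updates may depend on
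earlier outputs.

\begin{theorem}\label{thm:dynamic}
After $O(\sort(N)\log^2B)$ expected I/Os of preprocessing, the BFS levels of an
undirected graph can be maintained under arbitrary edge insertions and deletions with
$O(\sort(N)\log B)$ expected I/Os for each update. Moreover, for every constant $c$,
any $r$ updates can be processed with
\[O\big((r+\log B\log N)\,\sort(N)\log B\big)\]
I/Os in total, including preprocessing, with probability at least $1-N^{-c}$.
\end{theorem}

\begin{proof}
Divide the sequence into phases of $L$ updates. During a phase we preprocess the graph
as it was when the phase began, running $O(1)$ stages per update. Meanwhile we answer
the updates by Lemma~\ref{lem:snapshot}, using the preprocessing done in the previous
phase, or the initial one in the first phase. That graph differs from the current one
in at most $2L$ edges. This proves the first claim.

For the second claim we work in attempts. An attempt preprocesses the current graph
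with fresh random choices and serves the next $L$ updates, or all that remain. Its
expected cost is at most some $C=O(L^2\sort(N))$. We abort it after $2C$ I/Os and
start a new attempt at the first unanswered update. By Markov's inequality, each
attempt succeeds with probability at least $1/2$, whatever happened before. At most
$\lceil r/L\rceil$ successes are needed. By a Chernoff bound, $O(r/L+\log N)$ attempts
suffice with probability at least $1-N^{-c}$.
\end{proof}

\section{An Optimal Decremental Version}\label{sec:dec}

Under deletions the old levels are lower bounds for the new ones, and no clustering is
needed. We reorder the work of Even and Shiloach~\cite{ES} into sweeps over shrinking
sets of vertices. A sweep has to pass information from the tails of arcs to their
heads. Doing this by sorting would give amortized $O(\sort(N))$ I/Os per update. We
avoid the sorting with the wavelet matrix of Claude, Navarro and
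Ord\'o\~nez~\cite{CNO}. This is the only place where we use operations on single bits.

\medskip\noindent{\bf Two-way lists.}
Let the vertices be $0,\dots,n-1$, and let $w=\lceil\log_2n\rceil$. For $0\le b\le w$,
let $\pi_b$ be the lexicographic order of arcs $(u,v)$ by the key
$(v\bmod2^b,\,u,\,v)$. Thus $\pi_0$ sorts by tail and $\pi_w$ sorts by head. The order
$\pi_{b+1}$ arises from $\pi_b$ by a stable partition according to bit $b$ of the head.

A \emph{two-way list} for a set of $x$ arcs stores them in the orders $\pi_0$ and
$\pi_w$. It also stores bit vectors $R_0,\dots,R_{w-1}$ consecutively, where $R_b$ lists
bit $b$ of all heads in the order $\pi_b$. This takes $O(x)$ words.

\begin{lemma}\label{lem:twoway}
On two-way lists with $x$ arcs in total, each of the following takes $O(1+x/B)$ I/Os:
(a) given marks on the arcs in the order $\pi_0$, produce them in the order $\pi_w$;
(b) split a list into its marked and its unmarked arcs;
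(c) merge two disjoint lists.
\end{lemma}

\begin{proof}
Let $y_b$ be the bit vector of the marks in the order $\pi_b$. We obtain $y_{b+1}$ by
stably partitioning $y_b$ according to $R_b$. This gives (a). Each $\pi_b$ is the
restriction of a fixed order on all pairs of vertices. So for (b) we split every $R_b$
according to $y_b$, and the two arc lists according to $y_0$ and $y_w$. For (c) we merge
the two tail-sorted lists, and let $y_0$ record which list each arc came from. Given
$y_b$, we interleave the two old vectors for bit $b$ according to $y_b$. This yields the
new $R_b$, and from it $y_{b+1}$. The head-sorted lists are merged directly.

Each operation makes $O(1)$ scans of arc lists and $O(w)$ scans of $x$-bit vectors. If
$x\ge Bw$, one vector scan costs $O(x/(Bw))$ I/Os. If $x<Bw$, the current vectors fit
into $O(1)$ blocks of internal memory, and the sequences $R_0,\dots,R_{w-1}$ are read or
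written in a single pass.
\end{proof}

\medskip\noindent{\bf Processing a deletion.}
For each nonempty level, in increasing order, we store a \emph{bundle}. It consists of
the sorted list of the vertices of the level and a two-way list of the arcs leaving
them. Unreachable vertices are kept in a separate list.

To delete an edge, we scan the bundles and split off its two arcs. Let $d(v)$ and
$d'(v)$ now denote the levels before and after the deletion. For the vertices that were
reachable before, let $\Delta(v)=d'(v)-d(v)\ge0$. All these vertices start
\emph{unsettled}. Each has an \emph{offer}, initially $0$ for $s$ and $\infty$ for the
others.

We run rounds $j=0,1,\dots,n-1$, and stop early if all vertices are settled. Let $U_t$
be the set of unsettled vertices of old level $t$. Round $j$ performs the following
\emph{step $(j,t)$} for each nonempty $U_t$, in increasing order of $t$:
\begin{enumerate}
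\item Settle the vertices of $U_t$ whose offer equals $t+j$, and mark the arcs leaving
them.
\item Bring the marks into head order. Scan the marked heads together with $U_{t-1}$,
$U_t$ and $U_{t+1}$, and lower the offer of every unsettled marked head to $t+j+1$ if it
is larger.
\item Split off the settled vertices and their arcs as a bundle of new level $t+j$.
\end{enumerate}
Vertices that are still unsettled at the end join the unreachable list, and their arcs
are discarded. Round $j$ has produced a sequence $W_j$ of bundles, sorted by new level.
We merge these sequences from the last to the first, uniting bundles of equal level.
This restores the representation, and one scan writes the output.

\begin{lemma}\label{lem:rounds}
A vertex $v$ is settled in round $\Delta(v)$ if $\Delta(v)$ is finite, and is never
settled otherwise.
\end{lemma}

\begin{proof}
We use induction over the steps. All earlier steps settled vertices at their correct
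levels, so the offer of $v$ is at least $d'(v)$. At step $(j,t)$, a vertex $v\in U_t$ has
$\Delta(v)\ge j$, since it was not settled before. If its offer is $t+j$, then
$d'(v)\le t+j$, and so $\Delta(v)=j$.

Conversely, let $\Delta(v)=j$. The case $v=s$ is clear. Otherwise $v$ has a neighbor $u$
with $d'(u)=t+j-1$. As $d(u)\ge t-1$, either $\Delta(u)<j$, or $\Delta(u)=j$ and
$d(u)=t-1$. In both cases $u$ was settled in an earlier step. Since $|d(u)-t|\le1$, that
step lowered the offer of $v$ to $t+j$.
\end{proof}

\begin{theorem}\label{thm:dec}
The BFS levels of an undirected graph can be maintained deterministically under $r$ edge
deletions with $O((r+n)\,\scan(N))$ I/Os in total, including preprocessing. For $N=O(n)$
and $r=\Omega(n)$, the amortized I/O complexity of decremental BFS is $\Theta(n/B)$.
\end{theorem}

\begin{proof}
Give $v$ the weight $1+\deg(v)$, with degrees taken in the initial graph. Let $x_j$ be
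the total weight of the vertices that are unsettled when round $j$ begins. The round pops
their bundles from the stack, pushes $W_j$, and then pushes what remains unsettled.

A step involves at most three consecutive bundles. If each has at most $B$ words, the
step is done in internal memory while the bundles stream by. Otherwise the additive
constant of Lemma~\ref{lem:twoway} is charged to a bundle with more than $B$ words. Each
bundle takes part in at most three steps of the round. If $x_j\le B$, the whole round is
done in internal memory. So round $j$ costs $O(x_j/B)$ amortized I/Os. The same bound
holds for merging $W_j$ with the union of the later sequences.

By Lemma~\ref{lem:rounds}, a vertex takes part in at most $1+\min\{\Delta(v),n\}$ rounds.
Its finite increases sum to less than $n$ over the whole update sequence, and it becomes
unreachable at most once. It therefore takes part in at most $r+2n$ rounds altogether.
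The total weight is $O(N)$, so all rounds and merges cost $O((r+n)N/B)$ I/Os. Removing
the edge and writing the output add $O(N/B)$ I/Os per update.

For the preprocessing, run the internal-memory BFS with $O(N)$ I/Os. Then form the
bundles by sorting and $w$ stable partitions, with $O((N/B)\log N)$ I/Os. Both costs are
$O(nN/B)$, because $n\ge B$. Finally, every output lists $n$ vertices and so needs
$\Omega(n/B)$ I/Os.
\end{proof}

\section{Conclusions}\label{sec:concl}

BFS on general undirected graphs can be solved within a factor $\log^2B$ of sorting. The
factor drops to $\log B$ per update for arbitrary update sequences, and long decremental
sequences can be served at the cost of scanning.

We have neither reached $O(\sort(N))$ for static or incremental BFS, nor proved a lower
bound that excludes it. One factor $\log B$ is the number of times a record passes
through a pool. The second factor in the static bound arises because every scale is built
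by searches of its own. The method of Section~\ref{sec:dec} does not simply reverse for
insertions, because the sets to be swept then grow instead of shrinking. It also remains
open to obtain Theorems~\ref{thm:static} and~\ref{thm:dynamic} deterministically, or for
directed graphs.

\end{document}
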